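\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}

\title{Tight Cell-Probe Bounds for Dynamic Arithmetic Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how close a dynamic array over a small alphabet can come to its entropy, as a function of the time per operation. The main result is a cell-probe lower bound. If an $n$-bit array with $n/3$ ones is stored in $\log\binom{n}{n/3}+R$ bits, queries read $q$ cells of $w\ge\log n$ bits, and updates write $t$ cells, then
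\[
R\ \ge\ n/(qw)^{O(t)}.
\]
The bound allows randomization and amortization, and lets updates read memory for free. For $w=\Theta(\log n)$, constant time therefore forces redundancy $n/\polylog n$, and redundancy $n^{1-\Omega(1)}$ forces time $\Omega(\log n/\log\log n)$.

We also give a matching data structure, with $O(t)$ probes per operation and redundancy $O(n/\log^t n)$, whenever $t$ and the alphabet size are at most $(\log n)^{1/20}$. In particular, redundancy $n/\log^c n$ is achievable in constant time for every constant $c$. Both bounds carry over to dynamic dictionaries with a universe of linear size.
\end{abstract}

\section{Introduction}

A dynamic array $A[1,n]$ over an alphabet $\Sigma$ supports two operations: a query returns one entry, and an update overwrites one entry. If each symbol $\sigma$ occurs $f_\sigma$ times, then the array can be described, given these frequencies, in
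\[
\OPT:=\log\frac{n!}{\prod_\sigma f_\sigma!}
\]
bits. This is within $|\Sigma|\log(n+1)$ of the entropy $H(A)=\sum_\sigma f_\sigma\log(n/f_\sigma)$, the length achieved by arithmetic coding. Space beyond $\OPT$ is called \defn{redundancy}. How much redundancy is needed to make the two operations fast?

Blelloch, Hu, Kuszmaul, Li, and Zhou \cite{BHKLZ} recently obtained constant time with an overhead of $O(H(A)\log\log n/\log n)$ bits, up to additive terms. They also showed that $\omega(H(A)/\log n)$ bits are necessary for an alphabet of size about $\sqrt n$. Their lower bound comes from a dictionary lower bound \cite{LLYZlb} in which every update carries $\Theta(\log n)$ bits of data. It says nothing about the classical setting of arithmetic coding, where the alphabet is small and the frequencies are unequal.

In that setting, known results suggest that almost no redundancy might be needed. If the frequencies are equal, constant-time operations are possible in $\lceil n\log|\Sigma|\rceil$ bits \cite{DPT}. A \emph{static} array of biased bits can be queried with $O(1)$ probes and $\polylog n$ redundancy \cite{HLYZZ}. For a \emph{dynamic} array of biased bits, the best constant-time redundancy was $O(n\log\log n/\log n)$. To our knowledge, no superconstant cell-probe lower bound was known at any redundancy.

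\paragraph{This paper: the optimal tradeoff.}
Our main theorem shows that bias and updates together are expensive, although each is essentially free without the other.

\begin{theorem}\label{thm:lb}
Let $\eps\in(0,1]$ be a constant, let $w\ge\log n$, and let $q,t,R\ge1$. Fix frequencies $(f_\sigma)$ in which one symbol has frequency $k$ and another has frequency at least $(1+\eps)k$. Suppose that a randomized dynamic array with $w$-bit cells has the following guarantees.
\begin{itemize}
\item Whenever the array has frequencies $(f_\sigma)$, it occupies at most $\OPT+R$ bits with high probability, and each query is answered correctly within $q$ probes with high probability.
\item Updates write at most $t$ cells, either amortized in expectation, or each with high probability.
\end{itemize}
Then $R\ge k/(qw)^{O(t)}$, where the hidden constant depends only on $\eps$.
\end{theorem}

The theorem does not limit how many cells an update reads, and it does not assume history independence. Our second result shows that it is tight.

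\begin{theorem}\label{thm:ub}
Let $w=\Omega(\log n)$, and let $t\ge 1$ and $|\Sigma|$ be integers that are at most $(\log n)^{1/20}$. There is a dynamic array that always occupies
\[
\OPT+O(n/\log^t n)
\]
bits, where $\OPT$ refers to the current frequencies. In the cell-probe model, queries take $O(t)$ probes in the worst case and updates take $O(t)$ probes in expectation. On the word RAM, both take $O(t^2)$ worst-case time with high probability.
\end{theorem}

Take any constant-size alphabet with at least two symbols, and $w=\Theta(\log n)$. The two theorems show that the cell-probe complexity of dynamic arithmetic coding with redundancy $R$ is
\[
\Theta\left(\frac{\log(n/R)}{\log\log n}\right)\qquad\text{for}\quad n/2^{(\log n)^{1/20}}\le R\le n/\log n.
\]
So constant time is possible exactly when $R\ge n/\log^{O(1)}n$. The lower bound also holds for smaller $R$, where we do not prove a matching upper bound. It uses a high-probability bound on the query time, and does not cover queries that are fast only in expectation.

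\paragraph{Applications to dictionaries.}
A bit array is a dictionary over a dense universe. The tight dictionary lower bound of \cite{LLYZlb} requires a polynomially large universe or long values. In Section~\ref{sec:app} we obtain the tradeoff for $k$ keys from a universe of size $O(k)$. It is a different tradeoff from the one for large universes, and it separates static from dynamic dense dictionaries.

\subsection{Paper Overview}

\paragraph{Section \ref{sec:ub}: Dynamic Arrays over a Small Alphabet.}
We combine the spillover trees of P\v{a}tra\c{s}cu \cite{Pat} with the adapters of Li, Liang, Yu, and Zhou \cite{LLYZds}, which let variable-length components share memory. Resizing a component through an adapter is slow. However, an update changes each component by far less than a word. We lay out the components so that adapters are needed only when a length crosses a randomly shifted grid, which rarely happens.

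\paragraph{Section \ref{sec:lb}: The Lower Bound.}
View the array as a set of size $n/3$ that undergoes insertions and deletions. Suppose first that each cell changed during a long period is \emph{owned} by one updated position, and changes exactly when that position does. Consider a short window within the period. By editing owned cells, we can forge a memory state that performs the window's insertions and skips its deletions. The intended set is now larger than $n/3$. There are far more such sets than memory states, so some query must give a wrong answer. Either its position, or the owner of one of the $q$ cells it reads, is a skipped deletion. We can thus name a deletion in the window with $\log(q+1)$ bits, and repeat. This is too few bits to locate a random window within a much longer period.

Real cells need not have owners. We show that if they are far from having owners, then batches that are $(qw)^{O(1)}$ times longer can be performed with $\Omega(1)$ fewer cell changes per update. This can happen only $O(t)$ times. When it stops happening, the Friedgut--Kalai--Naor theorem supplies the owners.

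A small constant number of cell changes per update may still violate ownership. Each involves $w$ bits, which could be enough to describe the whole window. The last ingredient shows that these cells carry much less information than their size suggests.

\subsection{Prior Work}

P\v{a}tra\c{s}cu \cite{Pat} gave static arithmetic codes with $O(t)$ query time and redundancy about $n/((\log n)/t)^t$. Constant-time dynamic arrays with redundancy $O(n\log\log n/\log n)$ over constant alphabets go back to \cite{JSS,GRRV}, and \cite{BHKLZ} handles arbitrary alphabets. The closest upper bound to ours is that of \cite{LLYZds}, with redundancy $n/\polylog n$, query time $O((\log\log n)^2)$, and update time $O((\log\log n)^5)$. Later work \cite{KLZ,Dom} develops very succinct dynamic rank/select structures.

For static sets of density $1/3$, Viola \cite{Vio} proved that $q$ \emph{bit} probes require redundancy $n/2^{O(q)}-\log n$. By \cite{HLYZZ}, this has no analogue for cell probes. Vatedka, Chandar, and Tchamkerten \cite{VCT} proved bit-probe lower bounds for locally updatable compression under structural assumptions that include history independence. The closest lower bound to ours is that of Li, Liang, Yu, and Zhou \cite{LLYZlb}, recently adapted to very large universes in \cite{DAm}. We take from it the principle that a memory with little redundancy cannot remember the order of updates. Our induction loses a polynomial factor for each constant saved, as does the static lower bound of P\v{a}tra\c{s}cu and Viola for partial sums \cite{PV}.

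\section{Preliminaries}

Logarithms are base $2$, and $\oplus$ denotes symmetric difference. The space of a data structure is the length of the memory prefix that it uses, and the rest of memory reads as zero. Operation sequences are independent of the random bits. In Theorem~\ref{thm:lb}, random bits are free, and ``with high probability'' means with probability at least $1-n^{-2}$. The amortized guarantee is used only in the following form: at most $3n$ updates, starting from a fixed array, cause at most $3tn$ writes in expectation.

A \defn{virtual memory} is a sequence of words that can grow or shrink at its end. The upper bound uses two tools from \cite{LLYZds}.

\begin{lemma}[{\cite[Remark 5.2]{LLYZds}}]\label{lem:vm}
If $w=\Omega(\log(BL))$, then $B$ virtual memories of at most $L$ bits each can be stored together with $O(B\sqrt{Lw}+Bw)$ extra bits, so that accessing, allocating, or releasing a word takes $O(1)$ time.
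\end{lemma}

\begin{lemma}[{Adapters \cite[Section 2]{LLYZds}}]\label{lem:adapter}
There are explicit bijections from the disjoint union of $[\ell_1]$ and $[\ell_2]$ to $[\ell_1+\ell_2]$, depending only on $(\ell_1,\ell_2)$, such that changing one length by one changes $O(\log(\ell_1+\ell_2+2))$ images.
\end{lemma}

The lower bound uses two classical theorems.

\begin{lemma}[Blakley--Roy \cite{BR}]\label{lem:br}
For a symmetric nonnegative matrix $P$, a nonnegative unit vector $v$, and an integer $L\ge1$, we have $\langle v,P^Lv\rangle\ge\langle v,Pv\rangle^L$.
\end{lemma}

\begin{lemma}[Friedgut--Kalai--Naor \cite{FKN}]\label{lem:fkn}
Let $Y$ be uniform in $\{\pm1\}^u$. If $g:\{\pm1\}^u\to\{\pm1\}$ satisfies $\E\,(g(Y)-\sum_jc_jY_j)^2\le\xi$ for some reals $c_j$, then there are an index $j$ and a sign $s$ with $\Pr[g(Y)\ne sY_j]=O(\xi)$.
\end{lemma}

We write $\Ent$ for Shannon entropy, $I$ for mutual information, $h$ for binary entropy, $\KL$ for relative entropy, and $\kl(x\|y)$ for the relative entropy of two bits with means $x$ and $y$. We use the standard inequalities
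\begin{equation}\label{eq:kl}
\KL(P\|Q)\ge P(\mathcal E)\log\frac1{Q(\mathcal E)}-1\quad\text{for every event }\mathcal E,\qquad \kl(x\|y)\ge(\sqrt x-\sqrt y)^2.
\end{equation}
We also use the \defn{type bound}: there are at least $2^{u\Ent(p)}/(u+1)^L$ strings in $[L]^u$ with any attainable empirical distribution $p$.

\section{Dynamic Arrays over a Small Alphabet}\label{sec:ub}

In this section, we prove Theorem~\ref{thm:ub}. Let $g=\lfloor\sqrt{\log n}\rfloor$. We work with words of $w=g^2$ bits, which the machine can simulate with constant overhead. Set
\[
b=\lceil(\log n)^{1/20}\rceil,\qquad d=40t+60,\qquad N=b^d,
\]
so that $(\log n)^{2t+3}\le N\le n^{o(1)}$. We cut the array into \defn{chunks} of $N$ entries, and store any leftover entries in plain form. The entries of a chunk are the leaves of a complete $b$-ary tree of depth $d$.

\subsection{Encoding a Chunk}

We use a version of the spillover representation \cite{Pat} in which all lengths are explicit. The \defn{histogram} $\phi$ of a node lists the frequencies of the symbols below it. Let $\mathcal N(\phi)$ be the number of strings with histogram $\phi$. A \defn{split} of $\phi$ is a possible tuple $(\phi_1,\dots,\phi_b)$ of histograms of the children. There are at most $Z=(N+1)^{b|\Sigma|}$ splits. Let $r=\lceil\log(2NZ)\rceil$.

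Given $\phi$, the entries below a node are represented by
\[
M(\phi)=\max\{0,\lfloor\log\mathcal N(\phi)\rfloor-r\}
\]
bits of \defn{memory} and a \defn{spill} that takes one of $K(\phi)$ values. A leaf has $K=1$. The memory of an internal node has $b+1$ \defn{pieces}: the memories of its children, and a \defn{header} of $e=M(\phi)-\sum_iM(\phi_i)$ bits. We have $e\ge0$ because $\mathcal N(\phi)\ge\prod_i\mathcal N(\phi_i)$.

Combine the children's spills into one integer $0\le y<\prod_iK(\phi_i)$. The header stores $y\bmod2^e$, and the node's spill enumerates the pairs consisting of a split and a value of $\lfloor y/2^e\rfloor$. Thus
\[
K(\phi)=\sum_{\text{splits}}\Big\lceil2^{-e}\prod_iK(\phi_i)\Big\rceil .
\]

\begin{claim}
Every node has $K(\phi)\le2^{r+2}$.
\end{claim}
\begin{proof}
Let $\rho_i\ge1$ be the maximum of $K(\phi)2^{M(\phi)}/\mathcal N(\phi)$ at height $i$, so $\rho_0=1$. Rounding occurs only when $M(\phi)>0$, and then it adds at most $Z2^{M(\phi)}\le\mathcal N(\phi)/(2N)$ to the numerator. Since $\sum_{\text{splits}}\prod_i\mathcal N(\phi_i)=\mathcal N(\phi)$, we get $\rho_i\le\rho_{i-1}^b+1/(2N)$. Hence $\ln\rho_i\le(1+b+\dots+b^{i-1})/(2N)\le1/2$. Finally, $\mathcal N(\phi)\le2^{M(\phi)+r+1}$.
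\end{proof}

A split and all its spills therefore take $O(br)=o(\log n)$ bits. Encoding or decoding a node takes $O(1)$ time with lookup tables of size $n^{o(1)}$.

\subsection{Laying Out the Bits}

Each chunk draws an independent uniform \defn{offset} $\xi\in\{0,\dots,g-1\}$. A memory or header of $M$ bits is divided into a \defn{body} of
\[
W(M)=\max\{0,\lfloor(M-\xi)/w\rfloor-1\}
\]
words and a \defn{head} of $M'=M-wW(M)$ bits. The head has fewer than $3w$ bits, and it has at least $w$ bits unless the body is empty. The value of a header thus fits in its head, and its body is padding.

We further divide each head into a \defn{coarse part} of $g\max\{0,\lfloor(M'-\xi)/g\rfloor\}$ bits and a \defn{fine part} of fewer than $2g$ bits. Because $g$ divides $w$, the lengths of the body and of the coarse part depend only on $\lfloor(M-\xi)/g\rfloor$.

Consider an internal node with $M$ bits of memory and pieces of lengths $M_i$. Its \defn{pool} consists of the fine parts of its pieces, followed by their coarse parts. The function $W$ is superadditive, so $W(M)-\sum_iW(M_i)\ge0$. We cut that many words from the end of the pool, and call them \defn{pool words}. What remains has exactly the right length to be the node's head. The fine parts total at most $2g(b+1)\le w$ bits, so they all lie in this head.

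The node's body holds $b+2$ virtual memories, namely the pool words and the bodies of its pieces. We merge them by composing $b+1$ adapters. Changing one length by one then moves $O(b\log N)$ words. Address translations and lists of moves are read from tables of size $N^{O(b)}=n^{o(1)}$.

\paragraph{Total space usage.}
For each chunk, we store the offset and the root's histogram, spill, and head in $O(w)$ bits. The bodies of the roots are combined by Lemma~\ref{lem:vm}. Their total length is at most $\sum_{\text{chunks}}\log\mathcal N(\phi)\le\OPT$. The overhead per chunk is $O(\sqrt N\log n)=O(N/\log^tn)$, as required.

\subsection{Queries and Updates}

Suppose we know the histogram, spill, and head of a node. The spill gives its split, and hence all lengths. The head of any piece can then be assembled from the node's head and $O(1)$ pool words. We do this for the header and for the desired child, and recover the child's spill. Each word access is translated through at most $d$ ancestors, whose splits we already know. A query therefore takes $O(d)$ probes and $O(d^2)$ time.

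An update descends in the same way and re-encodes the path from the bottom up. It changes each $\mathcal N(\phi)$ on the path by a factor of at most $N$. So it changes $O(d)$ lengths of memories and headers, each by $O(\log N)$ bits. Call the update \defn{smooth} if $\lfloor(M-\xi)/g\rfloor$ is unchanged for each such length $M$. The lengths do not depend on $\xi$, so an update fails to be smooth with probability $O(d\log N/g)$.

In a smooth update, no virtual memory changes length, and every coarse part keeps its distance from the end of its pool. At each node we replace two fine parts, which lie in the head, and overwrite two coarse parts in place. This has the same cost as a query.

In any other update, we read all pools on the path, resize, and write the new pools. Resizing takes $O(1)$ allocations or releases of pool words and header words per node. Each propagates through at most $d$ levels, and moves $O(b\log N)$ words per level at $O(d)$ time per word. The total is $O(d^3b\log N)$. The expected contribution of this case is
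\[
O(d^4b\log^2N/g)\le(\log n)^{7/20-1/2+o(1)}=o(1).
\]
This proves the cell-probe bounds, and gives $O(t^2)$ expected time on the word RAM.

\subsection{Deamortization}

Divide the updates into epochs of length $\lceil\sqrt n\rceil$. During an epoch, we record the latest value of each updated position in a trie of fanout $\lceil n^{1/4}\rceil$. This takes $O(1)$ time per operation and $O(n^{3/4})$ words. During the next epoch, we apply the recorded updates in the background, spending $O(t^2)$ steps per incoming update. Queries check the two active tries first. While a background update is in progress, a third trie holds the old contents of the words it has overwritten, so that queries see a consistent state. Emptying a trie costs no more than filling it.

An epoch records at most $N$ updates for any chunk. Its background work is therefore bounded by a sum of at most $\lceil\sqrt n\rceil$ independent variables, one per affected chunk, each at most $n^{o(1)}$. The mean is $O(t^2\sqrt n)$. By Hoeffding's inequality, the work finishes on time with probability $1-n^{-\omega(1)}$. Otherwise we finish it at once. This concludes the proof of Theorem~\ref{thm:ub}.

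\section{The Lower Bound}\label{sec:lb}

In this section, we prove Theorem~\ref{thm:lb}. The notation is independent of Section~\ref{sec:ub}. We may assume that $n$ is large, that $R\le k/100$, and that $t\le w/30$, since otherwise the theorem is trivial.

\subsection{From Updates to Cheap Pairs}

Call the two symbols in the theorem \defn{rare} and \defn{common}, and let $N\ge(2+\eps)k$ be their total frequency. The \defn{pattern} of an array is what remains when these two symbols are identified. Once the pattern is fixed, we number its $N$ free positions by $[N]$. For $x\subseteq[N]$, let $A_x$ be the array with this pattern that has the rare symbol exactly on $x$. Let $\Omega$ be the family of $k$-subsets of $[N]$.

A \defn{state} is any content of the first $\lfloor\OPT+R\rfloor$ bits of memory. Let $d(C,C')$ be the number of cells in which two states differ. Once the random bits are fixed, including those of the $n$ possible queries, we say that a state \defn{represents} $x$ if every query $i$ returns $A_x[i]$ within $q$ probes. We then call $x$ \defn{representable}. Here $x$ may have any size, and the state need not be reachable.

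An \defn{encoding} is a partial map $\enc$ from $\Omega$ to states such that $\enc(x)$ represents $x$. A pair $x,y$ is \defn{$\tau$-cheap} if both sets are in its domain and
\[
d(\enc(x),\enc(y))\le\tau\,|x\oplus y|.
\]
Let $\theta(m,\tau)$ be the fraction of $\tau$-cheap pairs among all pairs in $\Omega$ with $|x\oplus y|=m$. Set $R_0=2R+9$, and choose an even $m_0$ with $\sqrt{kR_0}\le m_0\le3\sqrt{kR_0}\le k$.

\begin{lemma}\label{lem:start}
We can fix the random bits, the pattern, and an encoding so that at most $2^{R_0}|\Omega|$ sets are representable and $\theta(m_0,30t)\ge2^{-R_0}$.
\end{lemma}
\begin{proof}
Write a uniformly random array with frequencies $(f_\sigma)$, and then perform $\lceil n/m_0\rceil$ batches. Each batch chooses $m_0/2$ random rare entries and $m_0/2$ random common entries, and switches first the former and then the latter. In the amortized case, some batch writes at most $3tm_0$ cells in expectation. In both cases, some batch writes at most $30tm_0$ cells with probability at least $0.9$. With probability $1-O(1/n)$, the memories before and after this batch are states that represent the current sets $x$ and $y$.

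For fixed random bits, each state decodes to at most one array. The arrays before and after the batch are uniform, and so is the pattern. Hence the expected number of states representing $x$ is at most $2^R$, and likewise for $y$. The expected number of representable sets is at most $2^R|\Omega|$. By Markov's inequality, with probability at least $1/2$, all the events above hold and none of these three numbers exceeds $16$ times its bound.

Fix random bits and a pattern that preserve this probability. The pair $(x,y)$ is still uniform at distance $m_0$. For each representable set in $\Omega$, independently choose its encoding uniformly among the states that represent it. Then $\E\,\theta(m_0,30t)\ge\frac12\cdot2^{-2(R+4)}=2^{-R_0}$.
\end{proof}

From now on these choices are fixed, and the update algorithm plays no further role.

\paragraph{Parameters.}
Choose a constant $\gamma\in(0,1/2)$ with $h(\gamma)+\gamma\le(1-\gamma)\log(1+\eps/2)$. Let $\delta>0$ be a sufficiently small multiple of $\gamma$. Let $\ell=(2qw)^{c_0}$ for a sufficiently large integer constant $c_0$ depending on $\delta$, and let $L=\ell^2$. In Sections~\ref{sec:walk}--\ref{sec:compress}, all hidden constants are absolute.

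\begin{lemma}[Main lemma]\label{lem:main}
Suppose that $\theta(m,\tau)\ge2^{-\eta m}$, where $\tau\le w$ and $\max\{R_0/m,\,m/k\}\le\eta\le L^{-8}$. Then $\theta(m',\tau-\delta)\ge2^{-L^8\eta m'}$ for some $m'\in[m,Lm]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lb} using Lemma~\ref{lem:main}]
Start with $m=m_0$, $\tau=30t$, and $\eta=m_0/k$, so that $\eta m\ge R_0$. Each application of the lemma replaces $(m,\tau,\eta)$ by $(m',\tau-\delta,L^8\eta)$, and preserves every hypothesis except possibly $\eta\le L^{-8}$. Since $\theta(m,\tau)=0$ for $\tau<0$, that hypothesis must fail within $30t/\delta$ applications. Therefore
\[
3\sqrt{R_0/k}\ \ge\ m_0/k\ \ge\ L^{-8(30t/\delta+1)},
\]
which gives $R\ge k/(qw)^{O(t)}$.
\end{proof}

It remains to prove Lemma~\ref{lem:main}. Let $D=L^3\eta m$, and note that
\begin{equation}\label{eq:D}
L^3R_0\le D\le m/L^5 .
\end{equation}

\subsection{Long Walks}\label{sec:walk}

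Let $x_0$ be uniform in $\Omega$, and for $i\in[L]$ let $x_i\in\Omega$ be uniform at distance $m$ from $x_{i-1}$. Let $T_i=x_{i-1}\oplus x_i$. Let $U$ be the set of positions that lie in exactly one $T_i$, and let $u=|U|$. Our window runs from time $a=L/2-\ell$ to time $b=L/2$. Call the walk \defn{good} if:
\begin{enumerate}
\item[(i)] every step is $\tau$-cheap;
\item[(ii)] $u\ge Lm-2D$;
\item[(iii)] no set $x_b\cup B'$ with $B'\subseteq x_a\setminus x_b$ and $|B'|\ge(1-\gamma)\ell m/2$ is representable.
\end{enumerate}

\begin{claim}\label{clm:good}
The walk is good with probability at least $2\cdot2^{-D}$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:br}, (i) has probability at least $2^{-\eta mL}\ge4\cdot2^{-D}$.

If (ii) fails, then at least $D$ of the $Lm$ flips repeat an earlier position. Given the previous flips, each is a repeat with probability at most $2Lm/k\le2L\eta$. So (ii) fails with probability at most $(2eL^2\eta m/D)^D\le2^{-D}$.

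For (iii), let $s_0=\ell m/2$, so that $|x_a\setminus x_b|\le s_0\le\eps k/5$. Since $N-k\ge(1+\eps)k$, we have $\binom N{k+j}\ge(1+\eps/2)^j|\Omega|$ for $j\le s_0$. This is the only use of the gap between the two frequencies. The law of the walk is invariant under permutations of $[N]$. Hence, given $|x_a\setminus x_b|$, adding a random $j$-subset of $x_a\setminus x_b$ to $x_b$ gives a uniform $(k+j)$-set. So (iii) fails with probability at most
\[
\sum_{j\ge(1-\gamma)s_0}\binom{s_0}j2^{R_0}(1+\eps/2)^{-j}\le2^{R_0-\gamma s_0}\le2^{-D}.\qedhere
\]
\end{proof}

The \defn{frame} of a walk consists of $x_0$, $U$, and the sets $T_i\setminus U$. Given the frame, the walk is determined by its \defn{schedule} $\lambda:U\to[L]$, which tells when each position of $U$ flips. The frame determines $x_L$. It also determines the set $z$ for which
\[
x_b=z\oplus V,\qquad\text{where }V=\{j\in U:\lambda(j)\le b\}.
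\]
Call a frame \defn{rich} if, given the frame, the walk is good with probability at least $2^{-D}$. By Claim~\ref{clm:good}, the frame is rich with probability at least $2^{-D}$.

\begin{claim}\label{clm:dense}
For a rich frame, the set $\mathcal F$ of schedules of good walks has size at least $2^{-5D}L^u$.
\end{claim}
\begin{proof}
The frame prescribes how many elements of $U\cap x_0$, and how many of $U\setminus x_0$, flip at each step. Given the frame, the schedule is uniform subject to these counts. Every count is at most $m/2$. If one of the two parts has size $u'$, then by the type bound, the fraction of its $L^{u'}$ schedules that have the prescribed counts is at least
\[
\big(2u'/(Lm)\big)^{u'}(n+1)^{-L}\ge e^{-(Lm/2-u')}(n+1)^{-L}.
\]
By (ii), the product of the two fractions is at least $e^{-2D}(n+1)^{-2L}\ge2^{-4D}$.
\end{proof}

\paragraph{Sampling a cheaper pair.}
Let $\pi$ be the law of a pair $(Y,Y')$ of subsets of $U$ in which $Y$ is uniform and each element lies in $Y\oplus Y'$ independently with probability $3/4$. Given a frame, the \defn{sampler} outputs $(x_0,x_L)$ with probability $1/2$. Otherwise it outputs $(z\oplus Y,z\oplus Y')$ for $(Y,Y')\sim\pi$. It \defn{succeeds} if its output is a $(\tau-\delta)$-cheap pair whose distance lies in $[m,Lm]$.

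\begin{lemma}\label{lem:frame}
For every rich frame, the sampler succeeds with probability at least $2^{-L^4D}$.
\end{lemma}

This implies Lemma~\ref{lem:main}. On a random frame, the sampler succeeds with probability at least $2^{-D-L^4D}\ge2^{-L^8\eta m}$. Its output law is invariant under permutations of $[N]$, so it is uniform once the sizes of the two sets and their distance are given. Some distance $m'\in[m,Lm]$ therefore has $\theta(m',\tau-\delta)\ge2^{-L^8\eta m}\ge2^{-L^8\eta m'}$.

For the rest of the section, fix a rich frame that violates Lemma~\ref{lem:frame}, and let $\lambda$ be uniform in $\mathcal F$. We will derive a contradiction.

\subsection{Assigning Owners to Cells}

Let $\nu$ be the law of $V$. By Claim~\ref{clm:dense}, its relative entropy from the uniform law is at most $5D$. For $V$ in the support of $\nu$, write $C(V)=\enc(z\oplus V)$. We show that $C(V)$ is close to a state in which each cell depends on at most one position.

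\begin{lemma}\label{lem:owners}
There are disjoint sets of cells $Q_j$ for $j\in U$, and states $\widehat C(V)$ for all $V\subseteq U$, with the following properties. Each $\widehat C(V)$ agrees with $\enc(x_0)$ outside $\bigcup_jQ_j$, and $\widehat C(V)$ and $\widehat C(V')$ differ exactly on $\bigcup_{j\in V\oplus V'}Q_j$. The sizes $\mu_j=|Q_j|$ satisfy
\[
(\tau-O(\delta))Lm\le\sum_j\mu_j\le\tau Lm,\qquad\sum_j\mu_j^2\le\frac{wm^2}{LD}.
\]
Finally, $\E_{V\sim\nu}\,d(C(V),\widehat C(V))=O(\delta Lm)$.
\end{lemma}

We first record what the failure of the sampler implies.

\begin{claim}\label{clm:far}
Suppose that $(V,V')$ has both marginals equal to $\nu$, and has relative entropy at most $4wL^3D$ from $\pi$. Then $\E\,d(C(V),C(V'))>(\tau-3\delta)\cdot3u/4$.
\end{claim}
\begin{proof}
Otherwise, by Markov's inequality, the event that both states are defined and differ in at most $(\tau-2\delta)\cdot3u/4$ cells has probability at least $\delta/w$. By \eqref{eq:kl}, its probability under $\pi$ is at least $2^{-(4wL^3D+1)w/\delta}\ge4\cdot2^{-L^4D}$.

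Under $\pi$, we have $|Y\oplus Y'|\ge(1-\delta/w)\cdot3u/4$ except with probability $\exp(-\delta^2u/w^2)$, which is at most $2^{-L^4D}$ by \eqref{eq:D}. When both events hold, the pair is $(\tau-\delta)$-cheap, since $\tau-2\delta\le(\tau-\delta)(1-\delta/w)$. So the sampler succeeds with probability more than $2^{-L^4D}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:owners}]
Let $C_0=\enc(x_0)$ and $C_L=\enc(x_L)$, and let $Q$ be the set of cells where they differ. The pair $(x_0,x_L)$ has distance in $[u,Lm]$ and is not a success. Therefore
\begin{equation}\label{eq:Q}
(\tau-\delta)u<|Q|\le\tau Lm\le(\tau+\delta)u.
\end{equation}
Call a cell \defn{stray} in $C(V)$ if its content agrees with neither $C_0$ nor $C_L$. A good walk makes at most $\tau Lm$ cell changes. Each cell of $Q$ changes at least once, and each stray cell at least twice. So $C(V)$ has at most $2\delta u$ stray cells.

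For $c\in Q$, let $g_c(V)=1$ if $C(V)$ agrees with $C_L$ at $c$, and let $g_c(V)=-1$ otherwise. Then
\begin{equation}\label{eq:dist}
d(C(V),C(V'))\le|\{c\in Q:g_c(V)\ne g_c(V')\}|+4\delta u.
\end{equation}

\paragraph{Generating $V$ from uniform bits.}
The support of $\nu$ may be exponentially sparse, so we cannot apply Fourier analysis to $g_c$ directly. We use a sequential coupling, as in \cite{Mar}. Identify subsets of $U$ with vectors in $\{\pm1\}^U$, and order $U$. Given a uniform $Y$, generate $V$ one coordinate at a time. Let $p_j=\nu(V_j=1\mid V_{<j})$ and $\beta_j=|p_j-1/2|$. If $Y_j$ is the value that $p_j$ makes less likely, then set $V_j=-Y_j$ with probability $2\beta_j$, using a fresh coin. In all other cases set $V_j=Y_j$. Then $V\sim\nu$ and $\Pr[V_j\ne Y_j]=\E\beta_j$. Pinsker's inequality and the chain rule give $\sum_j\E\beta_j^2=O(D)$.

Apply this procedure to both members of $(Y,Y')\sim\pi$, with independent coins, to obtain $(V,V')$. Given the earlier coordinates, the law of $(V_j,V'_j)$ is within total variation distance $\beta_j+\beta'_j$ of one coordinate of $\pi$. That coordinate gives each outcome probability at least $1/8$. Bounding relative entropy by $\chi^2$-divergence, coordinate $j$ contributes $O(\beta_j^2+\beta_j'^2)$. Thus $(V,V')$ has relative entropy $O(D)$ from $\pi$, and Claim~\ref{clm:far} applies.

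\paragraph{Finding the owners.}
Let $G_c(Y)=\E[g_c(V)\mid Y]\in[-1,1]$, and let $1-\xi_c$ be its Fourier weight on sets of size one. The coordinates of $Y$ and $Y'$ have correlation $-1/2$, so
\[
\E[g_c(V)g_c(V')]=\sum_{S\subseteq U}(-1/2)^{|S|}\widehat G_c(S)^2\ge-\frac{1-\xi_c}2-\frac{\xi_c}8.
\]
Hence $\Pr[g_c(V)\ne g_c(V')]\le3/4-3\xi_c/16$. Combining this with \eqref{eq:Q}, \eqref{eq:dist}, and Claim~\ref{clm:far} gives $\sum_c\xi_c=O(\delta u)$.

The function $G_c$ is within squared distance $\xi_c$ of its linear part. Also $\E(1-|G_c|)\le\E(1-G_c^2)\le\xi_c$. So the sign of $G_c$ is within squared distance $4\xi_c$ of that linear part, and it differs from $g_c(V)$ with probability at most $\xi_c/2$. Lemma~\ref{lem:fkn} now gives each $c\in Q$ an \defn{owner} $o(c)\in U$ and a sign $s_c$ such that
\begin{equation}\label{eq:dict}
\sum_{c\in Q}\Pr[g_c(V)\ne s_cY_{o(c)}]=O(\delta u).
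\end{equation}

\paragraph{Discarding heavy owners.}
Call a position \defn{heavy} if it owns more than $m/(L^2D)$ cells. There are at most $wL^3D$ heavy positions. Let $Q_j$ be empty if $j$ is heavy, and let it be the set of cells owned by $j$ otherwise. The two upper bounds on the sizes follow from $|Q|\le\tau Lm\le wLm$.

Generate a second pair $(V,V')$ as before, except that $Y'_j=Y_j$ for every heavy $j$. Each heavy coordinate contributes at most $3$ bits of relative entropy, so Claim~\ref{clm:far} still applies. By \eqref{eq:dist} and \eqref{eq:dict}, the expected distance between the two states is now at most $\frac34\sum_j\mu_j+O(\delta u)$. Hence $\sum_j\mu_j\ge\tau u-O(\delta u)\ge(\tau-O(\delta))Lm$.

\paragraph{Defining the states.}
For $c\in Q_j$, let $\widehat C(V)$ agree with $C_L$ if $s_cV_j=1$, and with $C_0$ otherwise. Elsewhere let it agree with $C_0$. A cell where $C(V)$ and $\widehat C(V)$ differ is stray, or has a heavy owner, or is counted in \eqref{eq:dict}, or lies in some $Q_j$ with $V_j\ne Y_j$. The first three kinds number $O(\delta u)$ in expectation. By Cauchy--Schwarz, the last kind contributes $\sum_j\mu_j\E\beta_j=O(m\sqrt{w/L})$, which is also $O(\delta u)$.
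\end{proof}

\subsection{The Patch Changes Slowly}

The \defn{patch} $P$ is the set of (address, content) pairs of $\enc(x_b)$ at the cells where it differs from $\widehat C(V)$. Let $T=\lambda^{-1}(b+1)$ and $V^+=V\cup T$. Define $P^+$ in the same way from $\enc(x_{b+1})$ and $\widehat C(V^+)$. Since the frame is fixed, $P$ is a function of $V$ and $P^+$ is a function of $V^+$. Each has at most $2wLm$ elements.

\begin{lemma}\label{lem:slow}
We have $\E|P\oplus P^+|=O(\delta m)$.
\end{lemma}
\begin{proof}
Let $Q_T=\bigcup_{j\in T}Q_j$. Let $\alpha$ and $\alpha^+$ count the cells of $Q_T$ that occur in $P$ and in $P^+$, respectively. Step $b+1$ changes at least $|Q_T|-\alpha-\alpha^+$ cells inside $Q_T$, and at most $\tau m$ cells in all. Outside $Q_T$, the patch changes only where the real state does. Therefore
\begin{equation}\label{eq:flux}
|P\oplus P^+|\le2(\tau m-|Q_T|)+3(\alpha+\alpha^+).
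\end{equation}

Suppose for a moment that $\lambda$ is uniform in all of $[L]^U$, and take a patch to be empty when it is undefined. Then $T$ contains each element of $U$ independently with probability $1/L$. Given $V$, it contains each element outside $V$ independently with probability $2/L$. Given $V^+$, it contains each element of $V^+$ independently with probability at most $2/L$. Under these three conditionings, respectively, $|Q_T|$, $\alpha$, and $\alpha^+$ are sums of independent terms with ranges at most $\mu_j$. By Hoeffding's inequality,
\[
\Big||Q_T|-\frac1L\sum_j\mu_j\Big|\le\delta m,\qquad\alpha\le\frac{2|P|}L+\delta m,\qquad\alpha^+\le\frac{2|P^+|}L+\delta m
\]
all hold, except with probability $4\exp(-2\delta^2LD/w)\le2^{-6D}$.

For $\lambda$ uniform in $\mathcal F$, the exceptional probability is at most $2^{-D}$, and it contributes at most $4wLm2^{-D}\le\delta m$ to the expectation. Outside the exception, $\tau m-|Q_T|\le O(\delta m)$ and $|P^+|\le|P|+\tau m+|Q_T|\le|P|+3wm$. Since $\E|P|=O(\delta Lm)$, the lemma follows from \eqref{eq:flux}.
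\end{proof}

\paragraph{Isolating the deletions.}
We now condition on the schedule of the insertions $U\setminus x_0$, and on the set
\[
U'=\{j\in U\cap x_0:\lambda(j)>a\}
\]
of deletions still pending at time $a$. By the chain rule and Markov's inequality, we can fix these so that Lemma~\ref{lem:slow} still holds, with a larger constant, and $\lambda$ has relative entropy at most $15D$ from the uniform law under the same conditioning. Define
\[
B=\{j\in U':\lambda(j)\le b\},\qquad B^+=\{j\in U':\lambda(j)\le b+1\}.
\]
Now $V=V_0\cup B$ for a fixed set $V_0$. So $P$ is a function of $B$, and similarly $P^+$ is a function of $B^+$.

The frame determines the sizes $s=|B|$, $s'=|B^+\setminus B|$, and $|U'|$. By (ii), they are within $2D$ of $\ell m/2$, $m/2$, and $(L-a)m/2$, respectively. In particular, $K:=|U'|/s=\Theta(\ell)$. The uniform law treats all nested pairs of these sizes alike, so
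\begin{equation}\label{eq:HB}
\Ent(B,B^+)\ge\log\left[\binom{Ks}s\binom{Ks-s}{s'}\right]-15D.
\end{equation}
Consequently, each of $\Ent(B)$, $\Ent(B^+\mid B)$, and $\Ent(B\mid B^+)$ is within $15D$ of its largest possible value.

\subsection{The Patch Has Little Entropy}

Charging $w$ bits for every change to the patch during the window would give a bound of order $\delta sw$. This can far exceed $\Ent(B)\approx s\log K$. The next lemma replaces $w$ by $\log K$. Its proof is in the spirit of bounds on extracting common randomness from correlated sources \cite{BM}.

\begin{lemma}\label{lem:entropy}
We have $\Ent(P)=O(\delta s\log K)+O(s)$.
\end{lemma}
\begin{proof}
Let $F=P\oplus P^+$ and $\kappa=\E|F|=O(\delta m)$. Let $J$ be a uniformly random subset of the (address, content) pairs outside $F$, and let
\[
Z=(J,P\cap J)=(J,P^+\cap J).
\]
Given $(B,B^+)$, the set $J$ has relative entropy $|F|$ from a uniformly random set of pairs. So $I(J;B,B^+)\le\kappa$: avoiding a changed pair costs only one bit. Since $Z$ is a function of $(J,B)$ and also of $(J,B^+)$,
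\begin{equation}\label{eq:Z}
I(Z;B^+\mid B)\le\kappa,\qquad I(Z;B\mid B^+)\le\kappa.
\end{equation}

\paragraph{Bounding $I(Z;B)$.}
Order $U'$. Let $W_j$ consist of $Z$ and the restrictions of $B$ and $B^+$ to the positions before $j$. Put
\[
\rho_j=\Pr[j\in B\mid W_j],\quad\rho'_j=\Pr[j\in B^+\setminus B\mid W_j],\quad p=\frac{s'}{Ks-s},\quad p'=\frac{s'}{s+s'}.
\]
Then $\sum_j\E\rho_j=s$ and $\sum_j\E\rho'_j=s'$. By the chain rule,
\[
\Ent(B^+\mid B,Z)\le\sum_j\E\Big[(1-\rho_j)\,h\Big(\frac{\rho'_j}{1-\rho_j}\Big)\Big]
=(Ks-s)h(p)-\sum_j\E\Big[(1-\rho_j)\kl\Big(\frac{\rho'_j}{1-\rho_j}\,\Big\|\,p\Big)\Big].
\]
By \eqref{eq:HB}, \eqref{eq:Z}, and the type bound, the left side is at least $(Ks-s)h(p)-\kappa'$, where $\kappa'=\kappa+16D=O(\delta m)$. Applying \eqref{eq:kl} gives the first inequality below. The same argument for $\Ent(B\mid B^+,Z)$, with $(s+s')h(p')$ in place of $(Ks-s)h(p)$, gives the second:
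\[
\sum_j\E\Big(\sqrt{\rho'_j}-\sqrt{p(1-\rho_j)}\Big)^2\le\kappa',\qquad
\sum_j\E\Big(\sqrt{\rho'_j}-\sqrt{p'(\rho_j+\rho'_j)}\Big)^2\le\kappa'.
\]
It follows that
\[
\sum_j\E\Big(\sqrt{p'(\rho_j+\rho'_j)}-\sqrt{p(1-\rho_j)}\Big)^2\le4\kappa'.
\]
When $\rho_j\ge4p/p'$, the square in this sum is at least $p'\rho_j/4$. So such terms contribute at most $16\kappa'/p'=O(\delta s)$ to $\sum_j\E\rho_j$. Since $p'/p=\Theta(K)$, the other terms give
\[
\Ent(B\mid Z)\ge\sum_j\E\Big[\rho_j\log\frac1{\rho_j}\Big]\ge(1-O(\delta))\,s\,(\log K-O(1)).
\]
As $\Ent(B)\le s\log(eK)$, we conclude that $I(Z;B)=O(\delta s\log K)+O(s)$.

\paragraph{Recovering the patch.}
We have $\Ent(P\cap J\mid J)\le I(Z;B)$, because $P\cap J$ is a function of $(J,B)$. The same bound holds for the set $J'$ of pairs outside $F\cup J$, which has the same conditional law as $J$. Given $F$, the pair $(J,J')$ is independent of $P$. Hence
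\[
\Ent(P)\le\Ent(F)+\Ent(P\mid F,J,J')\le\Ent(F)+\kappa+2I(Z;B).
\]
An (address, content) pair takes $O(w)$ bits, so $\Ent(F)=O(w(\kappa+1))=O(wm)=O(s)$.
\end{proof}

\subsection{Compressing the Deletions}\label{sec:compress}

We finish by describing $B$ with fewer bits than \eqref{eq:HB} allows. As in Moser's entropy compression argument \cite{Mos}, a violated constraint gives a short name to an unknown object.

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
The decoder knows everything that we have fixed, and receives $P$. It maintains a set $B_0\subseteq B$, initially empty. From $B_0$ it computes the \defn{forged state} $M(B_0)$, obtained by overwriting $\widehat C(V_0\cup B_0)$ with $P$. It also computes the set
\[
y=z\oplus(V_0\cup B_0)=x_b\cup(B\setminus B_0).
\]
Note that $M(B)=\enc(x_b)$ and that $B\subseteq x_a\setminus x_b$.

While $|B_0|<\gamma s/2$, we have $|B\setminus B_0|\ge(1-\gamma)\ell m/2$. By (iii), the set $y$ is not representable. The decoder finds the first query $i$ that fails to return $A_y[i]$ within $q$ probes on $M(B_0)$. There are two cases.
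\begin{itemize}
\item The position $i$ is in $B\setminus B_0$.
\item Otherwise $A_y[i]=A_{x_b}[i]$, which is the answer that the query returns on $M(B)$ within $q$ probes. So one of the first $q$ cells that it reads in $M(B_0)$ has a different content in $M(B)$. That cell lies in $Q_j$ for some $j\in B\setminus B_0$.
\end{itemize}
In either case, one number in $\{0,\dots,q\}$ identifies a new element of $B$, which the decoder adds to $B_0$.

After $r=\lceil\gamma s/2\rceil$ rounds, we send the rest of $B$ explicitly. By Lemma~\ref{lem:entropy},
\[
\Ent(B)\le\Ent(P)+r\log(q+1)+\log\binom{Ks}{s-r}\le\Big(1-\frac\gamma2+O(\delta)\Big)s\log K+s\log(q+1)+O(s).
\]
On the other hand, \eqref{eq:HB} gives $\Ent(B)\ge s\log K-O(s)$. Therefore
\[
(\gamma/2-O(\delta))\log K\le\log(q+1)+O(1).
\]
This is false, because $\delta$ is a small multiple of $\gamma$ and $K=\Theta((2qw)^{c_0})$ with $c_0$ large. The contradiction proves Lemma~\ref{lem:frame}, and with it Theorem~\ref{thm:lb}.
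\end{proof}

\section{Applications}\label{sec:app}

Throughout this section, $w=\Theta(\log n)$, where $n$ is the length of the array or the size of the universe. The guarantees on time and space are understood as in Theorem~\ref{thm:lb}.

\subsection{Dense dynamic dictionaries}

\begin{corollary}
Let $(2+\eps)k\le n\le O(k)$, and let $k/2^{(\log k)^{1/20}}\le R\le k/\log k$. Consider maintaining at most $k$ keys from $[n]$ in $\log\binom nk+R$ bits, under insertions, deletions, and membership queries. The optimal number of probes per operation is $\Theta(\log(k/R)/\log\log k)$.
\end{corollary}
\begin{proof}
For the upper bound, store the characteristic vector using Theorem~\ref{thm:ub}. For the lower bound, start the sequence of Lemma~\ref{lem:start} from the empty set. It never holds more than $k$ keys, so Theorem~\ref{thm:lb} applies. If operations take $T\le w$ probes, it gives $R\ge k/w^{O(T)}$. If $T>w$, there is nothing to prove.
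\end{proof}

For comparison, when $n=k^{1+\Theta(1)}$, redundancy $R<k$ requires $\Omega(\log(k/R))$ probes \cite{LLYZlb}. So dense dictionaries are strictly easier than sparse ones.

\subsection{Polynomially small redundancy}

\begin{corollary}
Suppose that a dynamic bit array uses $H(A)+n^{1-\Omega(1)}$ bits. If its queries take $\polylog n$ probes, then its updates write $\Omega(\log n/\log\log n)$ cells. If its updates write $O(1)$ cells, then its queries take $n^{\Omega(1)}$ probes.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:lb} with $k=\lfloor n/3\rfloor$. Since $H(A)\le\OPT+O(\log n)$, we get $t\log(qw)=\Omega(\log n)$.
\end{proof}

The static dictionary of \cite{HLYZZ} achieves such redundancy at density $1/3$ with constant query time. Thus no data structure with those guarantees can also support updates in $o(\log n/\log\log n)$ time. The corollary also applies to compressed memories whose space is measured against higher-order empirical entropy \cite{JSS,GRRV}, since that entropy is at most $H(A)$.

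\end{document}
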